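\documentclass[oneside,a4paper,11pt,notitlepage]{article}
\usepackage[left=0.8in, right=0.8in, top=1.5in, bottom=1.5in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\overline{\Gamma}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Alexandrov-Fenchel inequalities for arbitrary $k$-convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove the Alexandrov-Fenchel inequality between $\int H_{k-1}$ and $\int H_k$ for every closed $k$-convex hypersurface of $\R^n$, up to an explicit constant which tends to the optimal value when $k$ is fixed and $n\to\infty$. There is no assumption of star-shapedness, symmetry, topology or embeddedness. For $k\geq2$, such an inequality was known without assumptions of this kind only under $(k+1)$-convexity, by work of Chang and Wang, even allowing a non-sharp constant. The hypothesis of $k$-convexity cannot be lowered. We also prove that $\int H_k$ controls the $(n-k-1)$-dimensional Hausdorff content of the hypersurface, and we give an application to Tso's symmetrization for Hessian equations.
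\end{abstract}

\section{Introduction}
Comparison principles obtained by symmetrization rest on an isoperimetric inequality for the level sets of the solution. In the work of Talenti \cite{Talenti} on the Monge-Amp\`ere equation and of Tso \cite{Tso} on the $k$-Hessian equations, each level set is replaced by a ball with the same quermassintegral, and the geometric ingredient is the family of Alexandrov-Fenchel inequalities. The quantitative versions of Masiello and Salerno \cite{MS} and of Porricelli and Salerno \cite{PS} rely on the same inequalities. All these results need convex level sets. Convexity is automatic for the Monge-Amp\`ere equation, whereas the level sets of an admissible solution of the $k$-Hessian equation are in general only $(k-1)$-convex. One is thus led to the following problem.

Let $\Sigma$ be a smooth closed hypersurface immersed in $\R^n$, $n\geq3$, with a chosen unit normal, and let $H_0=1,H_1,\dots,H_{n-1}$ be its normalized mean curvatures. The quermassintegrals and the mean radii of $\Sigma$ are
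\[
W_i=\frac1n\int_\Sigma H_{i-1}\,d\mathcal H^{n-1},\qquad \zeta_i=\Big(\frac{W_i}{\omega_n}\Big)^{\frac1{n-i}},\qquad 1\le i\le n-1,
\]
where $\omega_n$ is the volume of the unit ball. If $\Sigma=\partial\Omega$, we use the outer normal and set $W_0=|\Omega|=\omega_n\zeta_0^n$. The hypersurface, or the domain it bounds, is \emph{$k$-convex} if $H_1,\dots,H_k\geq0$. For convex domains and $1\le k\le n-2$, the Alexandrov-Fenchel inequality reads
\begin{equation}\label{AF}
\frac{W_{k+1}}{\omega_n}\geq\Big(\frac{W_k}{\omega_n}\Big)^{\frac{n-k-1}{n-k}},\qquad\text{that is,}\qquad \zeta_k\le\zeta_{k+1}.
\end{equation}
It is conjectured that \eqref{AF} holds for all $k$-convex domains. The problem goes back to Trudinger \cite{Tru94,Tru97}, whose argument turned out to be incomplete (see \cite{GL}).

Inequality \eqref{AF} is known under additional hypotheses. Guan and Li \cite{GL} proved it for star-shaped domains (see \cite{Li,SW} for spiral-star-shaped and for axisymmetric domains). For $k=1$ it holds for outward minimizing domains \cite{FS,AFM}. Very recently, J.~Li and X.~Li proved it for $n=3$ \cite{LL2}, and for $k=n-2$ when $\Sigma$ is a topological sphere \cite{LL1}.

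For general $k$-convex domains much less is known, even if a multiplicative constant is allowed in \eqref{AF}. For $k=1$ the resulting inequality follows from that of Michael and Simon \cite{MiS}, and Brendle's theorem \cite{Brendle} gives a constant which tends to $1$ as $n\to\infty$. For $k\geq2$, Chang and Wang \cite{CW} obtained \eqref{AF} with a dimensional constant under the stronger assumption of $(k+1)$-convexity. To our knowledge, for $k\geq 2$ no estimate of $W_k$ in terms of $W_{k+1}$ alone was available in the whole class of $k$-convex domains. Our main result provides one.

\begin{theorem}\label{main}
Let $1\le k\le n-2$ and let $\Sigma$ be a smooth closed $k$-convex hypersurface immersed in $\R^n$. Then
\begin{equation}\label{maineq}
\frac{W_{k+1}}{\omega_n}\geq\frac1{C_{n,k}}\Big(\frac{W_k}{\omega_n}\Big)^{\frac{n-k-1}{n-k}},\qquad\text{where}\quad C_{n,k}:=\min\Big\{6n^5,\ n^{\frac{8k^2}{n-k}}\Big\}.
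\end{equation}
\end{theorem}

The sphere shows that no constant smaller than $1$ is possible. Hence \eqref{maineq} is asymptotically sharp as $n\to\infty$, for fixed $k$ and more generally for $k^2\log n=o(n)$. In terms of mean radii it reads $\zeta_k\le C_{n,k}^{1/(n-k-1)}\zeta_{k+1}$, and this factor tends to $1$ as soon as $(n-k)/\log n\to\infty$. No inequality of the form \eqref{maineq} holds for $(k-1)$-convex domains (Remark \ref{tube}). We do not obtain the constant $1$, so the sharp form \eqref{AF} of the conjecture is not settled here.

Iterating \eqref{maineq}, and using the classical isoperimetric inequality $\zeta_0\le\zeta_1$, we obtain all the other inequalities of the family.

\begin{corollary}\label{chain}
Let $0\le l\le k\le n-2$ and let $\Omega\subset\R^n$ be a smooth bounded $k$-convex open set. Then
\[
\zeta_l\le\Theta_{n,k}\,\zeta_{k+1},\qquad\text{where}\quad\Theta_{n,k}:=\prod_{i=1}^kC_{n,i}^{\frac1{n-i-1}},\quad\Theta_{n,0}:=1 .
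\]
\end{corollary}

Our method can be localized, and it then shows that $W_{k+1}$ also controls the size of $\Sigma$ in the sense of Hausdorff content.

\begin{theorem}\label{boxing}
Under the assumptions of Theorem \ref{main}, there is $c=c(n)>0$ such that for every $x_0\in\Sigma$
\begin{equation}\label{density}
\sup_{r>0}\ \frac1{r^{n-k-1}}\int_{\Sigma\cap\overline B_r(x_0)}H_k\,d\mathcal H^{n-1}\geq c .
\end{equation}
Consequently $\Sigma$ is covered by finitely many balls whose radii satisfy $\sum_ar_a^{n-k-1}\le C(n)\,W_{k+1}$.
\end{theorem}

The last statement is the analogue for quermassintegrals of Gustin's boxing inequality \cite{Gustin}. For connected $\Sigma$ and $k=n-2$ it bounds the diameter by $C(n)W_{n-1}$, as Topping's inequality \cite{Topping} does for $n=3$.

Finally, we return to the problem from which we started. Let $2\le k\le n-1$, let $\Omega$ be a smooth bounded open set, and let $u\in C^\infty(\overline\Omega)$ solve
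\begin{equation}\label{hess}
\begin{cases}
S_k(-D^2u)=f&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $S_i$ is the $i$-th elementary symmetric function of the eigenvalues, $f>0$ in $\overline\Omega$, and $u$ is admissible, that is, $S_i(-D^2u)\geq0$ for $i\le k$. Let $u^\#_{k-1}$ be Tso's symmetrization of $u$ and let $v$ be the radial solution of the symmetrized problem in the ball $\Omega^*_{k-1}$ (see Subsection \ref{symm}).

\begin{corollary}\label{tso}
With no convexity assumption on the level sets of $u$,
\[
u^\#_{k-1}\le\gamma_{n,k}\,v\quad\text{in }\Omega^*_{k-1},\qquad\text{where}\quad\gamma_{n,k}:=\big(C_{n,k-1}^{k+1}\,\Theta_{n,k-2}^n\big)^{\frac1k}.
\]
For fixed $k$, $\gamma_{n,k}=1+O(n^{-1}\log n)$.
\end{corollary}

We now describe the idea behind Theorem \ref{main}. On a $k$-convex hypersurface the Newton tensor $T_{k-1}$ is nonnegative and divergence free. It may degenerate, but it is always uniformly elliptic in $n-k$ directions, an observation due to Lin and Trudinger \cite{LT}. We therefore project $\Sigma$ onto a random subspace of dimension exactly $n-k$, and we test $T_{k-1}$ against the optimal transport map from the shadow of $\Sigma$ to a ball. This map depends only on the shadow, so no curvature of order higher than $k$ appears. The mean volume of the shadows is then bounded by $W_k$, by applying the Chern-Lashof inequality to the $k$-dimensional sections.

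The combination of projection, optimal transport and averaging over subspaces is due to Castillon \cite{Castillon}, and it is also the starting point of \cite{CW}; there the subspaces have the same dimension as $\Sigma$. Testing a nonnegative divergence-free tensor against a transport map is the mechanism of Serre's compensated integrability \cite{Serre}. The new points here are the choice of the dimension, the use of the shadow as the source of the transport, and the estimate of the shadows of a $k$-convex hypersurface.

\medskip
Section \ref{Sec2} fixes the notation and recalls the known facts that we use. Section \ref{Sec3} contains the algebraic and integral-geometric lemmas, and the proofs of the results stated above are given in Section \ref{Sec4}.

\section{Notation and Preliminaries}\label{Sec2}
Throughout the paper
\[
m:=n-1,\qquad j:=n-k\geq2 .
\]
Integrals over a submanifold are taken with respect to its Riemannian measure. When no confusion is possible we identify subsets of $\Sigma$ with their images in $\R^n$.

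\subsection{G\aa rding cones}
For $\kappa\in\R^d$ we denote by $\sigma_l(\kappa)$ the $l$-th elementary symmetric function, by $(\kappa|i)\in\R^{d-1}$ the vector obtained by deleting $\kappa_i$, and by $|\kappa|$ the vector $(|\kappa_1|,\dots,|\kappa_d|)$. The Euclidean norm of $\kappa$ is $\|\kappa\|$, and $\mathbf 1=(1,\dots,1)$. We have
\begin{equation}\label{sigma}
\sigma_l(\kappa)=\sigma_l(\kappa|i)+\kappa_i\,\sigma_{l-1}(\kappa|i),\qquad\sum_{i=1}^d\sigma_l(\kappa|i)=(d-l)\,\sigma_l(\kappa).
\end{equation}
The closed G\aa rding cone is $\G_k=\{\kappa:\sigma_1(\kappa),\dots,\sigma_k(\kappa)\geq0\}$. The following properties are classical (see \cite{Garding,LT}).
\begin{itemize}
\item[(G1)] If $\kappa\in\G_k$, then $(\kappa|i)\in\G_{k-1}$. More generally, if the eigenvalues of a quadratic form lie in $\G_k$, those of its restriction to a hyperplane lie in $\G_{k-1}$.
\item[(G2)] If $\kappa,\mu\in\G_k$, then $\sum_i\mu_i\,\sigma_{k-1}(\kappa|i)\geq0$.
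\item[(G3)] For every $z\in\R^d$, the polynomial $s\mapsto\sigma_k(z+s\mathbf 1)$ has only real roots, and $z+s\mathbf1\in\G_k$ whenever $s$ is not smaller than the largest one.
\end{itemize}

\subsection{The Newton tensor}
Let $\nu$ be the normal of $\Sigma$, let $A=D\nu$ be the second fundamental form, and let $\kappa\in\R^m$ be the vector of principal curvatures, with principal directions $e_1,\dots,e_m$. Thus $\sigma_i:=\sigma_i(\kappa)=\binom miH_i$, and $k$-convexity means that $\kappa\in\G_k$ everywhere. The Newton tensor $T=T_{k-1}$ is
\[
T=\sum_{i=1}^m\tau_i\,e_i\otimes e_i,\qquad\tau_i:=\sigma_{k-1}(\kappa|i).
\]
We regard it as a symmetric endomorphism of $\R^n$ which vanishes on $\nu$. It satisfies $\tr T=j\sigma_{k-1}$ and $\tr(TA)=k\sigma_k$, it is divergence free on $\Sigma$ \cite{Reilly}, and it is nonnegative if $\Sigma$ is $k$-convex. Splitting a smooth map $X:\Sigma\to\R^n$ into its tangential and normal parts, we get
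\begin{equation}\label{firstvar}
\int_\Sigma\sum_{i=1}^m\tau_i\,\langle D_{e_i}X,e_i\rangle=k\int_\Sigma\sigma_k\,\langle X,\nu\rangle .
\end{equation}

\subsection{Shadows and sections}\label{sections}
We denote by $\E$ the average over the subspaces $E\subset\R^n$ of dimension $j$, with respect to the rotation invariant probability measure. We write $F=E^\perp$, so that $\dim F=k$, and $\pi_E,\pi_F$ for the orthogonal projections.

\begin{definition}
The \emph{mean shadow} of a compact set $Z\subset\Sigma$ is $\mathcal V_j(Z):=\E\,|\pi_EZ|$, where $|\cdot|$ is the Lebesgue measure of $E$.
\end{definition}

The Jacobian of $\pi_E:\Sigma\to E$ is $|\pi_F\nu|$. By Sard's theorem, for almost every $y\in E$ the section $S_y=\Sigma\cap(y+F)$ is a closed immersed hypersurface of $y+F$, possibly empty (a finite set if $k=1$). The coarea formula reads
\begin{equation}\label{coarea}
\int_E\Big(\int_{S_y}g\Big)\,dy=\int_{\{\pi_F\nu\neq0\}}g\,|\pi_F\nu|\qquad\text{for Borel }g\geq0 .
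\end{equation}
At a point of $S_y$ the tangent space is $L=F\cap\nu^\perp$ and the unit normal is $\pi_F\nu/|\pi_F\nu|$. Hence the second fundamental form of $S_y$ is
\begin{equation}\label{meusnier}
A_L/|\pi_F\nu|,
\end{equation}
where $A_L$ is the restriction of the quadratic form $A$ to $L$.

The Chern-Lashof inequality \cite{CL} says that the Gauss-Kronecker curvature $K$ of a nonempty closed immersed hypersurface $S\subset\R^k$ satisfies
\begin{equation}\label{CL}
\int_S|K|\geq k\omega_k ,
\end{equation}
with equality for spheres. For $k=1$ we set $K=1$. In this case \eqref{CL} holds for the nonempty sections $S_y$, because a transversal line meets $\Sigma$ an even number of times.

\subsection{Symmetrization}\label{symm}
Let $u$ be an admissible solution of \eqref{hess}. Since $\Delta u<0$, we have $u>0$ in $\Omega$ and, by Hopf's lemma, $\nabla u\neq0$ on $\partial\Omega$. The set $\mathcal R$ of regular values of $u$ in $[0,\max u)$ is relatively open, has full measure and contains $0$. For $t\in\mathcal R$, the set $\Omega_t=\{u>t\}$ is $(k-1)$-convex by (G1). Writing $\zeta(t)=\zeta_{k-1}(\Omega_t)$, we set
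\[
\Omega^*_{k-1}=B_{\zeta(0)}(0),\qquad u^\#_{k-1}(x)=\sup\{t\in\mathcal R:\ \zeta(t)>|x|\}.
\]
Let $f^*$ be the decreasing rearrangement of $f$, extended by zero beyond $|\Omega|$. The radial solution of $S_k(-D^2v)=f^*(\omega_n|x|^n)$ vanishing on $\partial\Omega^*_{k-1}$ is
\begin{equation}\label{v}
v(r)=\int_r^{\zeta(0)}\bigg(\frac1{\binom nk\omega_n\rho^{n-k}}\int_0^{\omega_n\rho^n}f^*(s)\,ds\bigg)^{\frac1k}d\rho .
\end{equation}
For $t\in\mathcal R$, the divergence structure of $S_k$ and the first variation of $W_{k-1}$ give (see \cite{Reilly,Tso})
\begin{equation}\label{levelid}
\int_{\partial\Omega_t}H_{k-1}|\nabla u|^k=\frac n{\binom nk}\int_{\Omega_t}f\,dx,\qquad\int_{\partial\Omega_t}\frac{H_{k-1}}{|\nabla u|}=n\omega_n\,\zeta(t)^{n-k}\,(-\zeta'(t)).
\end{equation}

\section{Useful Lemmas}\label{Sec3}
The first two lemmas are the only places where the algebra of $\G_k$ enters. Versions with unspecified constants follow from \cite{LT}. We give complete proofs because we need to know how the constants depend on $n$.

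\begin{lemma}\label{elliptic}
Let $\kappa\in\G_k\subset\R^m$ and order the numbers $\tau_i=\sigma_{k-1}(\kappa|i)$ so that $\tau_1\le\dots\le\tau_m$. Then the $j$ largest ones satisfy
\[
(\tau_k\cdots\tau_m)^{\frac1j}\geq\theta\,\sigma_{k-1}(\kappa),\qquad\text{where}\quad\theta:=\max\Big\{\frac1{k^2},\ \exp\Big(-\frac{k^2(1+2\log k)}j\Big)\Big\}.
\]
\end{lemma}
\begin{proof}
We may assume that $k\geq2$ and $\sigma_{k-1}(\kappa)>0$. Set $t_i=\tau_i/\sigma_{k-1}(\kappa)\geq0$, so that $\sum_it_i=j$. We apply (G2) with two choices of $\mu$.

\smallskip\noindent\emph{Step 1: $t_k\geq k^{-2}$.} Let $\varepsilon=1/(k(j-1))$, and let $\mu\in\R^m$ have the first $k$ entries equal to $1$ and the last $j-1$ equal to $-\varepsilon$. For $l\le k$,
\[
\sigma_l(\mu)=\sum_{r=0}^l(-1)^r\binom k{l-r}\binom{j-1}r\varepsilon^r .
\]
The absolute values of the terms are nonincreasing in $r$, because the ratio of two consecutive ones is at most $k(j-1)\varepsilon=1$. Hence $\mu\in\G_k$. Writing $S=t_1+\dots+t_k$, property (G2) gives $S\geq\varepsilon(j-S)$, so that
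\[
kt_k\geq S\geq\frac j{k(j-1)+1}\geq\frac1k .
\]

\smallskip\noindent\emph{Step 2: $\sum_i(t_i-1)^2\le(k-1)^2$.} Let $z=\frac jm\mathbf1-t$. Since $\sigma_1(z)=0$ and $\sigma_2(z)=-\|z\|^2/2$,
\[
\binom mk^{-1}\sigma_k(z+s\mathbf1)=s^k-\binom k2\frac{\|z\|^2}{m(m-1)}\,s^{k-2}+\cdots .
\]
The $k$ roots are real, their sum is zero, and the sum of their squares is $k(k-1)\|z\|^2/(m(m-1))$. By the Cauchy-Schwarz inequality, the square of each root is at most $(k-1)/k$ times this sum. So no root exceeds
\[
s_0=\frac{(k-1)\|z\|}{\sqrt{m(m-1)}},
\]
and $\mu=z+s_0\mathbf 1\in\G_k$ by (G3). Now (G2) reads $-\|z\|^2+js_0\geq0$. Since $j\le m-1$ and $m-j=k-1$, we get
\[
\sum_{i=1}^m(t_i-1)^2=\|z\|^2+\frac{(k-1)^2}m\le(k-1)^2\Big(\frac{j^2}{m(m-1)}+\frac1m\Big)\le(k-1)^2 .
\]

\smallskip\noindent\emph{Step 3: conclusion.} For $t\geq k^{-2}$ we have
\[
t-1-\log t=(t-1)^2\int_0^1\frac{s\,ds}{1+s(t-1)}\le(t-1)^2\,\frac{2\log k}{1-k^{-2}}\le(1+2\log k)(t-1)^2 .
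\]
The mean of $t_1,\dots,t_{k-1}$ is at most $j/m\le1$, so $\sum_{i\geq k}(t_i-1)=-\sum_{i<k}t_i\geq-(k-1)$. Therefore
\[
\sum_{i=k}^m\log t_i\geq-(k-1)-(1+2\log k)(k-1)^2\geq-k^2(1+2\log k).
\]
Together with Step 1, this proves the lemma.
\end{proof}

\begin{lemma}\label{absolute}
Let $l\geq0$, $d\geq1$ and $\kappa\in\G_{l+1}\subset\R^{l+d}$. Then
\[
\sigma_l(|\kappa|)\le\binom{l+2d-2}l\,\sigma_l(\kappa).
\]
\end{lemma}
\begin{proof}
We argue by induction on $l$, with $d$ fixed. The case $l=0$ is trivial. For $l\geq1$, write $\sigma=\sigma_l(\kappa)$ and $a_i=\sigma_l(\kappa|i)$. By (G1) and \eqref{sigma}, we have $a_i\geq0$ and $\sum_ia_i=d\sigma$. Hence $\sum_i(a_i-\sigma)^+\le(d-1)\sigma$, and
\[
\sum_i|\kappa_i|\,\sigma_{l-1}(\kappa|i)=\sum_i|\sigma-a_i|=l\sigma+2\sum_i(a_i-\sigma)^+\le(l+2d-2)\,\sigma .
\]
The induction hypothesis applies to each $(\kappa|i)\in\G_l\subset\R^{l-1+d}$, and gives
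\[
l\,\sigma_l(|\kappa|)=\sum_i|\kappa_i|\,\sigma_{l-1}\big(|(\kappa|i)|\big)\le\binom{l+2d-3}{l-1}(l+2d-2)\,\sigma=l\binom{l+2d-2}l\sigma .\qedhere
\]
\end{proof}

Next we show that the ellipticity given by Lemma \ref{elliptic} survives a random projection. We set
\[
T_E:=\pi_E\,T|_E:E\to E .
\]

\begin{lemma}\label{grass}
At every point of a $k$-convex hypersurface,
\[
\E\,(\det T_E)^{\frac1j}\geq\theta\beta\,\sigma_{k-1},\qquad\text{where}\quad\beta:=\Big(e^2j^2\binom nk\Big)^{-\frac1j}.
\]
\end{lemma}
\begin{proof}
Let $P$ be the span of the principal directions $e_k,\dots,e_m$ corresponding to the $j$ largest eigenvalues of $T$, and let $J$ be the Jacobian of $\pi_E:P\to E$. Since $T\geq\sum_{i\geq k}\tau_i\,e_i\otimes e_i$, we have $\det T_E\geq J^2\tau_k\cdots\tau_m$. By Lemma \ref{elliptic} and Jensen's inequality, it is enough to prove that $\E\log J^2\geq j\log\beta$.

By rotation invariance we may fix $E=\R^j\times\{0\}$ and take for $P$ the span of the columns of an $n\times j$ standard Gaussian matrix $G$. If $G_0$ is the upper $j\times j$ block of $G$, then $J^2=\det(G_0^TG_0)/\det(G^TG)$. By Gram-Schmidt orthogonalization, the numerator is distributed as a product of independent chi-square variables with $1,\dots,j$ degrees of freedom, and the denominator as a similar product with $k+1,\dots,k+j$ degrees of freedom. The logarithm of a chi-square variable with $d$ degrees of freedom has mean $\log2+\psi(d/2)$, where $\psi$ is the digamma function. This mean lies in $[\log d-2/d,\log d]$, because $\log x-1/x\le\psi(x)\le\log x$. Hence
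\[
\E\log J^2\geq\sum_{i=1}^j\Big(\log\frac i{k+i}-\frac2i\Big)\geq-\log\binom nk-2(1+\log j)=j\log\beta .\qedhere
\]
\end{proof}

The last lemma provides our test functions.

\begin{lemma}\label{transport}
Let $Y\subset\R^j$ be compact and let $\varepsilon>0$. There is a smooth convex function $\phi$ on $\R^j$ such that
\[
|\nabla\phi|\le1\quad\text{in }\R^j,\qquad\det D^2\phi\geq\frac{\omega_j}{|Y|+\varepsilon}\quad\text{on }Y .
\]
\end{lemma}
\begin{proof}
Choose $\delta>0$ so that the open $\delta$-neighbourhood $U$ of $Y$ has measure at most $|Y|+\varepsilon$. By Brenier's theorem \cite{Brenier}, there is a convex function $\phi_0$ whose gradient pushes the normalized Lebesgue measure of $U$ forward to that of the unit ball. Replacing $\phi_0$ by the supremum of its supporting affine functions at the points of $U$, we may assume that it is $1$-Lipschitz on $\R^j$. The absolutely continuous part $Q$ of its distributional Hessian satisfies $\det Q=\omega_j/|U|$ almost everywhere in $U$ \cite[Theorem 4.4]{McCann}, and the singular part is nonnegative.

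Let $\phi=\phi_0*\varrho$, where $\varrho$ is a mollifier supported in $B_\delta$. Then $D^2\phi\geq Q*\varrho$. Since $\det^{1/j}$ is monotone and concave on nonnegative matrices, on $Y$ we have
\[
(\det D^2\phi)^{\frac1j}\geq(\det Q)^{\frac1j}*\varrho=(\omega_j/|U|)^{\frac1j}.\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{Sec4}
Both theorems follow from two estimates which go in opposite directions. Lemma \ref{key} bounds $\int H_{k-1}$ by the product of $\int H_k$ and the $j$-th root of the mean shadow. Lemma \ref{shadow} bounds the mean shadow by $\int H_{k-1}$. We state both in a form which can be localized.

\begin{lemma}\label{key}
Under the assumptions of Theorem \ref{main}, let $Z\subset\Sigma$ be compact and let $\eta\in C^\infty(\Sigma)$ satisfy $\eta\geq0$ and $\eta=1$ on $Z$. Then
\begin{equation}\label{keyeq}
\theta\beta\int_ZH_{k-1}\le\Big(\frac{\mathcal V_j(Z)}{\omega_j}\Big)^{\frac1j}\int_\Sigma\big(\eta H_k+|\nabla\eta|\,H_{k-1}\big).
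\end{equation}
\end{lemma}
\begin{proof}
Fix $E$ and $\varepsilon>0$, and let $\phi:E\to\R$ be given by Lemma \ref{transport} with $Y=\pi_EZ$. We use \eqref{firstvar} with $X=\eta\,(\nabla\phi)\circ\pi_E$. This gives
\[
\int_\Sigma\eta\,\tr(T_ED^2\phi)=k\int_\Sigma\eta\,\sigma_k\langle\nabla\phi,\nu\rangle-\int_\Sigma\langle T\nabla\eta,\nabla\phi\rangle\le\int_\Sigma\big(k\eta\,\sigma_k+j\,|\nabla\eta|\,\sigma_{k-1}\big),
\]
where we used $\sigma_k\geq0$, $|\nabla\phi|\le1$ and $0\le T\le(\tr T)I$. Both $T_E$ and $D^2\phi$ are nonnegative, so the integrand on the left is nonnegative everywhere. On $Z$, the arithmetic-geometric mean inequality gives
\[
\tr(T_ED^2\phi)\geq j\,(\det T_E)^{\frac1j}\Big(\frac{\omega_j}{|\pi_EZ|+\varepsilon}\Big)^{\frac1j}.
\]
Letting $\varepsilon\to0$, we obtain
\[
\int_Z(\det T_E)^{\frac1j}\le\Big(\frac{|\pi_EZ|}{\omega_j}\Big)^{\frac1j}\int_\Sigma\Big(\frac kj\,\eta\,\sigma_k+|\nabla\eta|\,\sigma_{k-1}\Big).
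\]
We now average over $E$, using Lemma \ref{grass} on the left and the concavity of $s\mapsto s^{1/j}$ on the right. Since $\frac kj\binom mk=\binom m{k-1}$, division by $\binom m{k-1}$ yields \eqref{keyeq}.
\end{proof}

For $x_0\in\Sigma$ and $r>0$ we write $\Sigma_r=\Sigma\cap\overline B_r(x_0)$.

\begin{lemma}\label{shadow}
Under the assumptions of Theorem \ref{main},
\begin{equation}\label{shadowglobal}
\mathcal V_j(\Sigma)\le\Lambda\,\omega_j\,\zeta_k^j,\qquad\text{where}\quad\Lambda:=\binom{k+2j-3}{k-1}.
\end{equation}
Moreover, for every $x_0\in\Sigma$ and $r>0$,
\begin{equation}\label{shadowlocal}
\mathcal V_j(\Sigma_r)\le C(n)\sum_{i=0}^{k-1}r^{i+1-k}\int_{\Sigma_{3r}}H_i .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Proof of \eqref{shadowglobal}.} For almost every $y\in\pi_E\Sigma$, the section $S_y$ satisfies \eqref{CL}. By \eqref{meusnier}, its Gauss-Kronecker curvature is $\det A_L/|\pi_F\nu|^{k-1}$. Integrating in $y$ and using \eqref{coarea}, we get
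\[
k\omega_k\,|\pi_E\Sigma|\le\int_{\{\pi_F\nu\neq0\}}|\det A_L|\,|\pi_F\nu|^{2-k}.
\]
We average over $E$. At a fixed point of $\Sigma$, the rotations which fix $\nu$ preserve $|\pi_F\nu|$ and act transitively on the $(k-1)$-dimensional subspaces of $\nu^\perp$. Hence $L$ is uniformly distributed and independent of $|\pi_F\nu|$, and
\begin{equation}\label{crofton}
k\omega_k\,\mathcal V_j(\Sigma)\le b\int_\Sigma\E\,|\det A_L|,\qquad b:=\E\,|\pi_F\nu|^{2-k}.
\end{equation}
For the unit sphere all the steps are equalities and $\det A_L=1$. This shows that $b$ is finite and equal to $k\omega_k\omega_j/(n\omega_n)$.

By the Cauchy-Binet formula,
\[
\det A_L=\sum_{|I|=k-1}p_I(L)^2\prod_{i\in I}\kappa_i ,
\]
where $p_I(L)$ are the Pl\"ucker coordinates of an orthonormal basis of $L$ in the frame $e_1,\dots,e_m$. Their squares add up to $1$, so by symmetry $\E\,p_I(L)^2=\binom m{k-1}^{-1}$. Lemma \ref{absolute} with $l=k-1$ and $d=j$ now gives
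\[
\E\,|\det A_L|\le\binom m{k-1}^{-1}\sigma_{k-1}(|\kappa|)\le\Lambda H_{k-1}.
\]
Since $\int_\Sigma H_{k-1}=n\omega_n\zeta_k^j$, inequality \eqref{shadowglobal} follows from \eqref{crofton}.

\smallskip\noindent\emph{Proof of \eqref{shadowlocal}.} Let $y\in\pi_E\Sigma_r$ be a regular value of $\pi_E|_\Sigma$, and choose $x_1\in S_y\cap\Sigma_r$. Every point $z\in y+F$ with $|z-x_1|<r$ has a nearest point $x\in S_y$. This point lies in $\Sigma_{3r}$, and $z$ lies on the normal line to $S_y$ at $x$, at distance less than $r$. Denoting by $\kappa^F\in\R^{k-1}$ the principal curvatures of $S_y$, the area formula for the normal map gives
\[
\omega_kr^k\le\int_{S_y\cap\Sigma_{3r}}\int_{-r}^r\prod_{a=1}^{k-1}|1+s\kappa_a^F|\,ds\le2r\sum_{i=0}^{k-1}r^i\int_{S_y\cap\Sigma_{3r}}\sigma_i(|\kappa^F|).
\]
The singular values of $A_L$, in decreasing order, are bounded by the corresponding ones of $A$. Hence \eqref{meusnier} and Lemma \ref{absolute} give, for $i\le k-1$,
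\[
\sigma_i(|\kappa^F|)\le|\pi_F\nu|^{-i}\,\sigma_i(|\kappa|)\le C(n)\,|\pi_F\nu|^{-i}H_i .
\]
We integrate over $y\in\pi_E\Sigma_r$, use \eqref{coarea}, and average over $E$. Since $\E\,|\pi_F\nu|^{1-i}\le1+b$ for $0\le i\le k-1$, we obtain \eqref{shadowlocal}.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
We apply \eqref{keyeq} with $Z=\Sigma$ and $\eta=1$, and then \eqref{shadowglobal}. This gives
\[
\theta\beta\,W_k\le\Lambda^{\frac1j}\,\zeta_k\,W_{k+1}.
\]
If $W_k=0$ there is nothing to prove. Otherwise we divide by $\omega_n\zeta_k$ and obtain \eqref{maineq} with the constant
\[
C:=\frac1\theta\Big(e^2j^2\binom nk\Lambda\Big)^{\frac1j}
\]
in place of $C_{n,k}$. It remains to check that $C\le C_{n,k}$. We use the elementary bound $\binom{p+q}p\le(q+1)^p$, which gives both $\Lambda\le k^{2j-2}$ and $\Lambda\le(2j-1)^{k-1}$.

First, $\theta^{-1}\le k^2$, $(ej)^{2/j}\le2e<6$, $\binom nk\le n^j$ and $\Lambda^{1/j}\le k^2$. Hence $C\le6nk^4\le6n^5$.

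Second, $\binom nk\le n^k$, $2j-1\le n^2$ and $\log n\geq1$. Hence
\[
j\log C\le k^2(1+2\log k)+2+2\log j+k\log n+2(k-1)\log n\le(3k^2+3k+2)\log n\le8k^2\log n .\qedhere
\]
\end{proof}

Corollary \ref{chain} follows at once, because a $k$-convex domain is $i$-convex for every $i\le k$ and $C_{n,i}\geq1$.

\begin{remark}\label{tube}
The hypothesis of Theorem \ref{main} cannot be weakened to $(k-1)$-convexity. Let $\Sigma$ be the boundary of the $\varepsilon$-neighbourhood of the unit sphere $\mathbb S^j\subset\R^{j+1}\times\{0\}\subset\R^n$. At the point $p+\varepsilon\nu$, with $p\in\mathbb S^j$, there are $k-1$ principal curvatures equal to $1/\varepsilon$ and $j$ equal to $\langle p,\nu\rangle/(1+\varepsilon\langle p,\nu\rangle)$. So $\Sigma$ is $(k-1)$-convex for small $\varepsilon$, and $\int_\Sigma\sigma_{k-1}\to k\omega_k\mathcal H^j(\mathbb S^j)>0$ as $\varepsilon\to0$. On the other hand $\int_\Sigma\sigma_k\to0$, because the leading term of the integrand is odd in $\nu$.
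\end{remark}

\begin{proof}[Proof of Theorem \ref{boxing}]
Fix $x_0\in\Sigma$ and define the scale invariant quantities
\[
\mu_i(r)=r^{i+1-n}\int_{\Sigma_r}H_i\quad(0\le i\le k),\qquad M(r)=\sum_{i=0}^{k-1}\mu_i(r).
\]
Below, $C$ and $C_0$ denote constants which depend only on $n$.

\smallskip\noindent\emph{Step 1: a superlinear estimate.} Let $1\le l\le k$. Since $\Sigma$ is $l$-convex, Lemmas \ref{key} and \ref{shadow} hold with $l$ in place of $k$. By \eqref{shadowlocal},
\[
\mathcal V_{n-l}(\Sigma_r)\le C\,r^{n-l}M(3r).
\]
We apply \eqref{keyeq} with $Z=\Sigma_r$ and a cutoff function $0\le\eta\le1$ supported in $\Sigma_{3r}$, with $|\nabla\eta|\le1/r$. We get
\[
\mu_{l-1}(r)\le C\,M(3r)^{\frac1{n-l}}\big(\mu_l(3r)+\mu_{l-1}(3r)\big).
\]
Summing over $l$, we find
\begin{equation}\label{superlinear}
M(r)\le C_0\,M(3r)^{\frac1n}\big(\mu_k(3r)+M(3r)\big)\qquad\text{whenever }M(3r)\le1 .
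\end{equation}

\smallskip\noindent\emph{Step 2: choice of the radius.} Let $\varepsilon=\min\{1,\ \omega_{n-1}/2,\ (2C_0)^{-n}\}$. We have $\liminf_{r\to0}M(r)\geq\omega_{n-1}$, while $M(r)\to0$ as $r\to\infty$. Hence the set $\{r:M(r)\geq\varepsilon\}$ is nonempty and bounded, and there is $r$ with $M(r)\geq\varepsilon>M(3r)$. For this $r$, \eqref{superlinear} gives $\varepsilon\le\frac12(\mu_k(3r)+\varepsilon)$. Thus $\mu_k(3r)\geq\varepsilon$, which proves \eqref{density}.

\smallskip\noindent\emph{Step 3: covering.} By Step 2, every point of $\Sigma$ is the centre of a ball $\overline B_\rho$ such that $\varepsilon\rho^{n-k-1}\le\int_{\Sigma\cap\overline B_\rho}H_k$. By compactness, finitely many of these balls cover $\Sigma$. Vitali's lemma selects a pairwise disjoint subfamily $\overline B_{\rho_a}$ such that the concentric balls of radii $r_a=3\rho_a$ still cover $\Sigma$. Since $H_k\geq0$,
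\[
\sum_ar_a^{n-k-1}\le\frac{3^{n-k-1}}\varepsilon\int_\Sigma H_k\le C\,W_{k+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{tso}]
We follow Tso's argument \cite{Tso}, with the notation of Subsection \ref{symm}. Since the level sets may change topology, we first check that $\zeta$ does not increase across critical values (compare \cite{Tru97}).

\smallskip\noindent\emph{Step 1: $\zeta$ is nonincreasing on $\mathcal R$.} Let $s<t$ belong to $\mathcal R$. For $\varepsilon>0$ set
\[
w=(\varepsilon^2+|\nabla u|^2)^{\frac12},\qquad X=-\frac{\nabla u}w,\qquad B=-D^2u .
\]
Where $\nabla u\neq0$, let $\nu=-\nabla u/|\nabla u|$ and $a=|\nabla u|^2/w^2\in(0,1)$. Then $DX=w^{-1}(I-a\,\nu\otimes\nu)B$. Computing principal minors in an orthonormal basis which contains $\nu$, and using (G1), we find
\[
S_{k-1}(DX)=w^{1-k}\big[(1-a)\,S_{k-1}(B)+a\,S_{k-1}(B_{\nu^\perp})\big]\geq0 .
\]
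At critical points $DX=B/\varepsilon$, and again $S_{k-1}(DX)\geq0$. We integrate the identity
\[
(k-1)\,S_{k-1}(DX)=\dive\Big(\sum_{i=0}^{k-2}(-1)^iS_{k-2-i}(DX)\,(DX)^iX\Big)
\]
over $\Omega_s\setminus\overline{\Omega_t}$ and let $\varepsilon\to0$. Near the two boundaries $X\to\nu$ in $C^1$, and $\nu^TD\nu=0$. Hence only the term $i=0$ contributes to the flux in the limit, and we obtain $\int_{\partial\Omega_s}\sigma_{k-2}\geq\int_{\partial\Omega_t}\sigma_{k-2}$. This means that $\zeta(s)\geq\zeta(t)$.

\smallskip\noindent\emph{Step 2: the differential inequality.} Let $t\in\mathcal R$. Theorem \ref{main}, applied with $k-1$ in place of $k$, and H\"older's inequality give
\[
\frac{n\omega_n\,\zeta(t)^{n-k}}{C_{n,k-1}}\le\int_{\partial\Omega_t}H_{k-1}\le\Big(\int_{\partial\Omega_t}H_{k-1}|\nabla u|^k\Big)^{\frac1{k+1}}\Big(\int_{\partial\Omega_t}\frac{H_{k-1}}{|\nabla u|}\Big)^{\frac k{k+1}}.
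\]
By \eqref{levelid}, this becomes
\[
\binom nk\omega_n\,\zeta(t)^{n-k}\le C_{n,k-1}^{k+1}\,(-\zeta'(t))^k\int_{\Omega_t}f\,dx .
\]
Corollary \ref{chain} gives $|\Omega_t|\le\Theta_{n,k-2}^n\,\omega_n\zeta(t)^n$. Since $f^*$ is nonincreasing,
\[
\int_{\Omega_t}f\,dx\le\int_0^{|\Omega_t|}f^*(s)\,ds\le\Theta_{n,k-2}^n\int_0^{\omega_n\zeta(t)^n}f^*(s)\,ds .
\]
In view of \eqref{v}, the last two estimates say that
\[
1\le\gamma_{n,k}\,\frac d{dt}v(\zeta(t))\qquad\text{for every }t\in\mathcal R .
\]

\smallskip\noindent\emph{Step 3: conclusion.} By Step 1, $v\circ\zeta$ is nondecreasing on $\mathcal R$, and it vanishes at $0$. The integral of the derivative of a monotone function does not exceed its increment, and $\mathcal R$ has full measure. Therefore $t\le\gamma_{n,k}\,v(\zeta(t))$ for every $t\in\mathcal R$. If $\zeta(t)>|x|$, it follows that $t\le\gamma_{n,k}\,v(|x|)$, and we conclude by taking the supremum over such $t$. The asymptotic behaviour of $\gamma_{n,k}$ follows from $\log C_{n,i}\le8i^2\log n/(n-i)$.
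\end{proof}

```

The bibliography above breaks off after [MiS]. Replace its last line (`\bibitem{P\v{S}} \end{thebibliography}`) with the following entries, which complete the paper.

```latex
\bibitem{PS} A.~Porricelli, F.~Salerno, A quantitative Talenti comparison principle for the Monge-Amp\`ere equation, arXiv:2611.41435.
\bibitem{Reilly} R.~C.~Reilly, Variational properties of functions of the mean curvatures for hypersurfaces in space forms, \emph{J. Differential Geom.} 8 (1973).
\bibitem{Serre} D.~Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).
\bibitem{SW} W.~Sheng, Y.~Wang, Alexandrov-Fenchel inequalities for closed axisymmetric hypersurfaces, arXiv:2610.15311.
\bibitem{Talenti} G.~Talenti, Some estimates of solutions to Monge-Amp\`ere type equations in dimension two, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 8 (1981).
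\bibitem{Topping} P.~Topping, Relating diameter and mean curvature for submanifolds of Euclidean space, \emph{Comment. Math. Helv.} 83 (2008).
\bibitem{Tru94} N.~S.~Trudinger, Isoperimetric inequalities for quermassintegrals, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11 (1994).
\bibitem{Tru97} N.~S.~Trudinger, On new isoperimetric inequalities and symmetrization, \emph{J. Reine Angew. Math.} 488 (1997).
\bibitem{Tso} K.~Tso, On symmetrization and Hessian equations, \emph{J. Analyse Math.} 52 (1989).
\end{thebibliography}

\end{document}
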